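\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Sharp scaling of wall-to-wall heat transport\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest heat flux $\Nu$ that an incompressible flow with
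enstrophy at most $\Pe^2$ can carry across a planar channel with no-slip walls.
Its order was known to lie between $\Pe^{2/3}(\ln\Pe)^{-4/3}$ and $\Pe^{2/3}$.
We show that the first law is the true one for steady flows and the second for
time-dependent flows. More generally, among flows with correlation time at
least $\tau$,
\[
 \sup\Nu\ \sim\ \frac{\Pe^{2/3}}{\ln^{4/3}\big(2+\min\{\tau,1\}\Pe^{4/3}\big)}.
\]
As a consequence, every steady state of two-dimensional Rayleigh--B\'enard
convection between no-slip walls satisfies $\Nu\lesssim\Ra^{1/2}(\ln\Ra)^{-2}$,
uniformly in the Prandtl number and the aspect ratio.
\end{abstract}

\tableofcontents

\section{Introduction and statement of main results}

Stirring a fluid speeds up the passage of heat through it, but the stirring has
to work against viscosity. The wall-to-wall problem, introduced by Hassanzadeh,
Chini and Doering \cite{HCD}, asks for the largest heat flux between two
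parallel walls that can be obtained with a given power. It is a model for the
design of heat exchangers. It also limits what natural convection can achieve,
since a flow driven by buoyancy is one of the competitors. In three dimensions
the scaling of the optimal flux is known \cite{Kumar}. In two dimensions the
upper and lower bounds of Tobasco and Doering \cite{TD,DT} differ by a power of
a logarithm. In this paper we close that gap. The answer depends on whether the
flow may vary in time.

\medskip

Let $\Omega=(\R/\Gamma\mathbb Z)\times(0,1)$, with coordinates $(x,z)$ and
period $\Gamma>0$. Let $\cA$ be the class of smooth divergence-free fields
$u=(v,w)$ on $\overline\Omega\times[0,\infty)$ which vanish on
$\partial\Omega$, and let $\cA_s\subset\cA$ consist of the steady ones. The
temperature solves
\begin{equation}\label{heat}
 \partial_tT+u\cdot\nabla T=\Delta T,\qquad
 T|_{z=0}=1,\quad T|_{z=1}=0,\quad T|_{t=0}=1-z .
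\end{equation}
We write $\la\cdot\ra$ for the mean over $\Omega$,
$\|f\|_p=\la|f|^p\ra^{1/p}$, and
$\overline{F}=\limsup_{t\to\infty}\frac1t\int_0^tF$. The heat flux is measured
by the Nusselt number
\[
 \Nu[u]\ :=\ 1+\overline{\la wT\ra},
\]
and the task is to maximize it under the enstrophy constraint
\begin{equation}\label{ens}
 \overline{\|\nabla u\|_2^2}\ \le\ \Pe^2 .
\end{equation}
For large $\Pe$ it is shown in \cite{TD,DT} that
\begin{equation}\label{gap}
 \frac{\Pe^{2/3}}{\ln^{4/3}\Pe}\ \lesssim\ \sup\Nu\ \lesssim\ \Pe^{2/3}.
\end{equation}
The lower bound comes from steady convection rolls which branch towards the
walls. Kumar \cite{Kumar} removed the logarithm in three dimensions with steady
branching pipes. He attributed it to a topological obstruction, namely that hot
and cold channels cannot pass each other in the plane, and conjectured that
steady planar flows cannot attain the upper bound in \eqref{gap}. Computations
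point the same way: the optimal steady flows found numerically have an exponent
close to $2/3$ in three dimensions \cite{MKS} and a smaller one in two
\cite{STD}.

To interpolate between steady and arbitrary flows, we let $\cA(\Pe,\tau)$, for
$\tau\ge0$, be the set of all $u\in\cA$ which satisfy \eqref{ens} and
\begin{equation}\label{corr}
 \tau\,\overline{\|\nabla u(\cdot+s)-\nabla u\|_2^2}\ \le\ s\,\Pe^2
 \qquad\text{for all time shifts }s>0 .
\end{equation}
We say that such flows have correlation time at least $\tau$. Condition
\eqref{corr} is void for $\tau=0$, and steady flows satisfy it for every $\tau$.

\begin{theorem}[Optimal heat flux]\label{thm1}
For all $\Pe\ge\Pe_0(\Gamma)$ the following holds.
\begin{enumerate}
\item (Steady flows)
\[
 \sup\big\{\Nu[u]:u\in\cA_s,\ \|\nabla u\|_2\le\Pe\big\}\ \sim\
 \frac{\Pe^{2/3}}{\ln^{4/3}\Pe}.
\]
\item (Time-dependent flows)
\[
 \sup\big\{\Nu[u]:u\in\cA(\Pe,0)\big\}\ \sim\ \Pe^{2/3}.
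\]
\item (Crossover) Uniformly in $\tau\ge0$,
\[
 \sup\big\{\Nu[u]:u\in\cA(\Pe,\tau)\big\}\ \sim\
 \frac{\Pe^{2/3}}{\ln^{4/3}\big(2+\min\{\tau,1\}\Pe^{4/3}\big)} .
\]
\end{enumerate}
The constants in the upper bounds are universal, and those in the lower bounds
depend only on $\Gamma$. The lower bounds hold for time-periodic flows with
$\|\nabla u(t)\|_2\le\Pe$ at all times.
\end{theorem}

The lower bound in (i) and the upper bound in (ii) are those of \eqref{gap}.
The new statements are the two opposite bounds and the crossover law.
Statement (i) confirms Kumar's conjecture and shows that the flows of Tobasco
and Doering are optimal among steady flows, up to a constant factor. By (ii),
time dependence gains an unbounded factor. By (iii), this gain requires very
fast changes: the full logarithm is still present for
$\tau=\Pe^{-4/3+\epsilon}$ with fixed $\epsilon>0$, and it disappears only for
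$\tau\lesssim\Pe^{-4/3}$. This is the diffusion time of a boundary layer of
thickness $\Pe^{-2/3}$.

\medskip

For steady flows we prove more than (i). The flux is controlled by a weighted
total variation of the velocity, and this gives information on all nearly
optimal flows.

\begin{theorem}[BV bound and consequences]\label{thm2}
Let $u\in\cA_s$. The following holds with constants independent of $\Gamma$.
\begin{enumerate}
\item (BV estimate) For every $r\in(0,\frac12]$,
\begin{equation}\label{BV}
 \Nu[u]\ \lesssim\ \frac1{r|\ln r|^2}
 +\frac1{|\ln r|^{5/3}}\Big\la\frac{|\nabla u|}{\sqrt{z+r}}\Big\ra^{2/3}.
\end{equation}
In particular, $\Nu[u]\lesssim1+\|\nabla u\|_1^{2/3}$.
\item (Nearly optimal flows) For every $\alpha>0$ there are
$c_\alpha,C_\alpha>0$ with the following property. If $\Pe\ge C_\alpha$,
$\|\nabla u\|_2\le\Pe$ and $\Nu[u]\ge\alpha\Pe^{2/3}(\ln\Pe)^{-4/3}$, then at
least $c_\alpha\ln\Pe$ of the layers $S_j=\{2^{-j}<z<2^{1-j}\}$, $j\ge1$,
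satisfy
\[
 c_\alpha\frac{\Pe^2}{\ln\Pe}\ \le\ \la\one_{S_j}|\nabla u|^2\ra\ \le\
 C_\alpha\frac{\Pe^2}{\ln\Pe}.
\]
\item (Steady convection) Let $\Ra\ge2$ and $\Pr\in(0,\infty]$. Suppose that
for some smooth $P$ and $T$ on $\overline\Omega$, with $T|_{z=0}=1$ and
$T|_{z=1}=0$,
\[
 \tfrac1{\Pr}\,u\cdot\nabla u+\nabla P=\Delta u+\Ra\,Te_z,\qquad
 u\cdot\nabla T=\Delta T .
\]
Then $\Nu[u]\le C\,\Ra^{1/2}(\ln\Ra)^{-2}$ with a universal constant $C$.
\end{enumerate}
\end{theorem}

By (ii), a nearly optimal steady flow has to be active on a number of scales
proportional to $\ln\Pe$, as the branching flows are. Statement (iii) improves,
for steady planar solutions, the bound $\Nu\lesssim\Ra^{1/2}$ of Howard
\cite{Howard} and of Doering and Constantin \cite{DC}. Such solutions can
therefore follow neither the law $\Ra^{1/2}$ nor Kraichnan's law
$\Ra^{1/2}(\ln\Ra)^{-3/2}$ \cite{Kraichnan}. Smaller bounds are known for
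stress-free walls \cite{WD} and for Prandtl numbers that grow with $\Ra$
\cite{CNO}. For no-slip walls and fixed finite $\Pr$ we are not aware of an
earlier bound of order $o(\Ra^{1/2})$. We do not claim that (iii) is sharp; the
rolls computed in \cite{WGD} suggest $\Nu\sim\Ra^{1/3}$.

\medskip

The logarithm appears because the enstrophy is the critical constraint. For the
other Lebesgue norms of $\nabla u$, time dependence gains either a power of
$\Pe$ or only a constant.

\begin{theorem}[Noncritical constraints]\label{thm3}
Let $1<p<\infty$, $p\ne2$. For large $\Pe$, and with constants depending on $p$
and $\Gamma$,
\begin{align*}
 \sup\big\{\Nu[u]:u\in\cA,\ \overline{\|\nabla u\|_p^p}\le\Pe^p\big\}\
 &\sim\ \Pe^{p/(2p-1)},\\
 \sup\big\{\Nu[u]:u\in\cA_s,\ \|\nabla u\|_p\le\Pe\big\}\
 &\sim\ \begin{cases}\Pe^{2/3}&\text{if }p<2,\\
 \Pe^{p/(2p-1)}&\text{if }p>2.\end{cases}
\end{align*}
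\end{theorem}

The proof of the upper bound has a parallel in the work of Brietzke and Kn\"upfer
\cite{BK} on thin ferromagnetic films. Their main tool
\cite[Lemma 3.1]{BK}, which goes back to \cite{KMN}, estimates the
$H^{1/2}$-norm by splitting the length scales at two cutoffs $r<R$. In the
middle range a square is traded for a supremum times a total variation. Every
dyadic scale then counts equally, and a factor $\ln(R/r)$ results. A good
choice of the cutoffs gives the scaling law, together with bounds on nearly
optimal states. Lemma \ref{lem-int} below makes a similar trade for the stream
function $\psi$, with the distance to the wall as the scale. It controls the
Dirichlet energy of a logarithmic cutoff in the variable $z+r+\psi^2/a$, where
$a$ is a parameter. Heuristically, this cutoff shows that a dyadic layer with
enstrophy $E$ has thermal resistance at least of order $E^{-1/3}$, whatever its
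height. If $L$ layers in series share the enstrophy $\Pe^2$, their resistance
is then at least of order $L^{4/3}\Pe^{-2/3}$.

\medskip

Some ingredients are borrowed. Lemma \ref{lem-up} is the upper
variational principle of \cite{DT}, a form of the background method \cite{DC}.
Lemma \ref{lem-bl} is the argument of Seis \cite{Seis}. Test functions which
depend on the stream function are classical in the study of a fixed cellular
flow at large amplitude \cite{FP}; here the estimate has to be uniform over all
flows. For the lower bounds we start from the layered rolls of \cite{TD,DT} and
let each layer reverse at random times. This allows much wider rolls away from
the walls. The mean flux is estimated with the Dirichlet form of the joint
process of position and signs, a standard device in the theory of Markov
processes \cite{KLO}. All statements that we use are proved below.

\medskip

\textbf{Structure of paper:} In Section \ref{sec2} we reduce both bounds to the
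choice of test functions. Section \ref{sec3} contains the upper bounds and the
proof of Theorem \ref{thm2}. The flows are constructed in Section \ref{sec4}.
Theorem \ref{thm1} follows from Propositions \ref{prp-upper} and
\ref{prp-lower}, where (i) and (ii) correspond to $\tau=1$ and $\tau=0$.
Theorem \ref{thm3} follows from Lemma \ref{lem-bl}, Theorem \ref{thm2}(i) and
Proposition \ref{prp-p}.

\medskip

\textbf{Notation:} The relation $A\lesssim B$ means $A\le CB$, and $A\sim B$
means $A\lesssim B\lesssim A$. In Sections \ref{sec2} and \ref{sec3} the
constant $C$ is universal. In Section \ref{sec4} it may depend on $\Gamma$ and
$p$. The stream function of $u=(v,w)\in\cA$ is $\psi=-\int_0^zv\,dz'$. It is
periodic in $x$, and
\[
 u=(-\partial_z\psi,\partial_x\psi),\qquad \psi|_{z=0}=0,\qquad
 \nabla\psi|_{\partial\Omega}=0 .
\]

\section{Reduction to test functions}\label{sec2}

By the maximum principle, $0\le T\le1$. The function $\theta=T-(1-z)$ vanishes
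on $\partial\Omega$ and at $t=0$, and it satisfies $|\theta|\le1$ and
\begin{equation}\label{theta}
 \partial_t\theta+u\cdot\nabla\theta=\Delta\theta+w .
\end{equation}
Since $w=\partial_x\psi$, we have $\la wT\ra=\la w\theta\ra$. Moreover
$\frac12\frac d{dt}\|\theta\|_2^2+\|\nabla\theta\|_2^2=\la w\theta\ra$ and
$\|\nabla T\|_2^2=1+\|\nabla\theta\|_2^2$. Hence
\begin{equation}\label{Nu}
 \Nu[u]\ =\ 1+\overline{\la w\theta\ra}\ =\ \overline{\|\nabla T\|_2^2}\ \ge\ 1 .
\end{equation}
By Poincar\'e's inequality, the $L^2$-distance between two solutions of
\eqref{theta} with zero boundary values contracts at least by the factor
$e^{-\pi^2t}$ in time $t$. In particular, for steady $u$ the Nusselt number may
be computed with the steady temperature.

\begin{lemma}[Test functions for the upper bound]\label{lem-up}
Let $u\in\cA$. Let $\eta$ be smooth with $0\le\eta\le1$, $\eta|_{z=0}=1$ and
$\eta|_{z=1}=0$, and let $J$ be a smooth vector field with
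$\partial_t\eta+u\cdot\nabla\eta=\Div J$. Then
\[
 \Nu[u]\ \le\ \overline{\|\nabla\eta\|_2^2+\|J\|_2^2}.
\]
\end{lemma}

\begin{proof}
The difference $\varphi=T-\eta$ vanishes on $\partial\Omega$ and solves
$\partial_t\varphi+u\cdot\nabla\varphi=\Delta T-\Div J$. Therefore
\[
 \frac d{dt}\|\varphi\|_2^2+2\la\nabla T\cdot\nabla\varphi\ra
 =2\la J\cdot\nabla\varphi\ra\le\|J\|_2^2+\|\nabla\varphi\|_2^2 .
\]
We insert
$2\nabla T\cdot\nabla\varphi=|\nabla T|^2+|\nabla\varphi|^2-|\nabla\eta|^2$ and
average in time. Since $|\varphi|\le1$, the claim follows from \eqref{Nu}.
\end{proof}

The next bound uses only one layer at the wall and holds for all flows.

\begin{lemma}[Boundary layer bound]\label{lem-bl}
Let $1\le p<\infty$ and $\Pe\ge1$. If $u\in\cA$ and
$\overline{\|\nabla u\|_p^p}\le\Pe^p$, then $\Nu[u]\le2\Pe^{p/(2p-1)}$.
\end{lemma}

\begin{proof}
For $0<\delta\le1$ we test \eqref{heat} with $(1-z/\delta)_+-(1-z)$, which
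vanishes on both walls. Averaging in time gives
\[
 \Nu[u]=\frac1\delta\,\overline{\la\one_{z<\delta}(wT-\partial_zT)\ra}.
\]
Since $0\le T\le1$ and $w|_{z=0}=0$, we have
$-\la\one_{z<\delta}\partial_zT\ra\le1$ and
$\la\one_{z<\delta}wT\ra\le\delta\la\one_{z<\delta}|\partial_zw|\ra$. By
H\"older's inequality, $\Nu[u]\le\delta^{-1}+\delta^{1-1/p}\Pe$. We choose
$\delta=\Pe^{-p/(2p-1)}$.
\end{proof}

We turn to lower bounds. Fix fields $u_1,\dots,u_n\in\cA_s$ and rates
$\gamma_1,\dots,\gamma_n\ge0$. For $\sigma\in\Sigma:=\{-1,1\}^n$ let
$u^\sigma=(v^\sigma,w^\sigma):=\sum_j\sigma_ju_j$, and let $\sigma^{(j)}$ be
$\sigma$ with the $j$-th sign reversed. The operator
\[
 (\cS\Phi)^\sigma:=\frac12\sum_j\gamma_j\big(\Phi^{\sigma^{(j)}}-\Phi^\sigma\big)
\]
generates the Markov chain in which the signs flip independently at rates
$\gamma_j/2$. Let $\cH=H^1_0(\Omega)^\Sigma$, and let $\lla\cdot\rra$ be the
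mean over $\Omega\times\Sigma$. Every $\Phi\in\cH$ has an orthogonal expansion
$\Phi^\sigma=\sum_I\Phi_I\prod_{j\in I}\sigma_j$ over the subsets $I$ of
$\{1,\dots,n\}$. It diagonalizes the symmetric form
$\cD(\Phi,\xi):=\lla\nabla\Phi\cdot\nabla\xi-\Phi\,\cS\xi\rra$:
\begin{equation}\label{walsh}
 \cD(\Phi):=\cD(\Phi,\Phi)=\sum_I\cD_I(\Phi),\qquad
 \cD_I(\Phi):=\|\nabla\Phi_I\|_2^2+\sum_{j\in I}\gamma_j\|\Phi_I\|_2^2 .
\end{equation}

\begin{lemma}[Test functions for the lower bound]\label{lem-low}
Suppose that $\xi\in\cH$ and $B>0$ satisfy
\begin{equation}\label{hyp}
 \big|\cD(\Phi,\xi)+\lla\Phi\,u^\sigma\cdot\nabla\xi\rra\big|\le B\,\cD(\Phi)^{1/2}
 \qquad\text{for all }\Phi\in\cH .
\end{equation}
Then there are smooth functions $b_j:\R\to[-1,1]$ with a common period such that
\begin{equation}\label{bj}
 \overline{|b_j(\cdot+s)-b_j|^2}\le4\gamma_js\qquad\text{for all }s>0
\end{equation}
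and such that $u=\sum_jb_j(t)u_j$ satisfies
\[
 \Nu[u]\ \ge\ 1+\frac{\lla w^\sigma\xi\rra^2}{2B^2}.
\]
In particular, $u$ is steady if all $\gamma_j$ vanish.
\end{lemma}

\begin{proof}
By \eqref{Nu} we may assume that $\lla w^\sigma\xi\rra\ne0$.

\emph{Step 1: The adjoint problem.} The operator $u^\sigma\cdot\nabla$ is
antisymmetric. By the Lax--Milgram lemma there is hence $\Phi\in\cH$ with
\begin{equation}\label{adj}
 -\Delta\Phi-\cS\Phi-u^\sigma\cdot\nabla\Phi=w^\sigma ,
\end{equation}
and $\Phi$ is smooth by elliptic regularity. Testing \eqref{adj} with $\Phi$
gives $D:=\cD(\Phi)=\lla w^\sigma\Phi\rra$. Testing with $\xi$ and using
\eqref{hyp} gives $D\ge\lla w^\sigma\xi\rra^2/B^2>0$. It remains to find $b_j$
with \eqref{bj} and $\Nu[u]\ge1+D/2$.

\emph{Step 2: A random flow.} Let $\sigma(t)$ be the Markov chain with generator
$\cS$, started from its invariant uniform distribution. Let $\theta$ solve
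\eqref{theta} for the velocity $u^{\sigma(t)}$, with zero initial and boundary
values. For fixed $\sigma$ the process $Y^\sigma(t):=\la\theta(t)\Phi^\sigma\ra$
is adapted, bounded and Lipschitz in $t$, with
\[
 \dot Y^\sigma=\big\la\theta\,(\Delta+u^{\sigma(t)}\cdot\nabla)\Phi^\sigma
 +w^{\sigma(t)}\Phi^\sigma\big\ra .
\]
By Dynkin's formula and \eqref{adj}, for every $t_0>0$,
\[
 \mathbb E\,Y^{\sigma(t_0)}(t_0)
 =\mathbb E\int_0^{t_0}(\dot Y+\cS Y)^{\sigma(t)}\,dt
 =t_0D-\mathbb E\int_0^{t_0}\la w^{\sigma(t)}\theta\ra\,dt .
\]
The left hand side is bounded. Hence
$F:=\frac1{t_0}\int_0^{t_0}\la w^{\sigma(t)}\theta\ra\,dt$ satisfies
$\mathbb EF\to D$ as $t_0\to\infty$. Also
$|F|\le K:=\max_\sigma\|w^\sigma\|_2$.

\emph{Step 3: Selection of a path.} We extend $\sigma|_{[0,t_0)}$ periodically.
By the law of large numbers, with probability tending to one each extended
$\sigma_j$ has at most $\gamma_jt_0$ jumps per period. Since $F$ is bounded, we
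can fix $t_0\ge K/D$ and a path with this property for which $F\ge\frac34D$.
The interval $(t,t+s]$ contains a jump of $\sigma_j$ for at most a fraction
$\gamma_js$ of all times $t$. Thus $\sigma_j$ satisfies \eqref{bj}.

Let $b_j$ be the convolution of $\sigma_j$ with a nonnegative mollifier. This
preserves \eqref{bj} and the bound $|b_j|\le1$. If $T,T'$ solve \eqref{heat}
for two velocities $u,u'$, then the energy estimate and $0\le T\le1$ give
$\frac d{dt}\|T-T'\|_2^2\le\|u-u'\|_2^2$. For a sufficiently narrow mollifier,
the flow $u=\sum_jb_ju_j$ and its solution $\theta$ therefore satisfy
$\frac1{t_0}\int_0^{t_0}\la w\theta\ra\,dt\ge\frac23D$.

Finally, for $i\in\mathbb N$ the function $\theta(it_0+\cdot)$ solves the same
equation as $\theta$, so that
$\|\theta(it_0+t)-\theta(t)\|_2\le e^{-\pi^2t}$. The mean of $\la w\theta\ra$
over each later period is hence at least
$\frac23D-K/(\pi^2t_0)\ge\frac12D$.
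\end{proof}

\section{Upper bound and distribution over scales}\label{sec3}

Throughout this section $a>0$ and $0<2r\le R\le1$. We write
\[
 \varrho:=z+r,\qquad L:=\ln\frac Rr\ge\ln2,\qquad
 X[u]:=\big\la\one_{z<2R}\,\varrho^{-1/2}|\nabla u|\big\ra .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
 \la\one_{z<2R}\,\varrho^{-1}\ra\le\ln(1+2R/r)\le3L,\qquad
 X[u]\le\sqrt{3L}\,\|\nabla u\|_2 .
\end{equation}
The following inequality bounds the kinetic energy near the level set
$\{\psi=0\}$ by a quantity which is linear in $u$.

\begin{lemma}[Interpolation inequality]\label{lem-int}
Let $u\in\cA_s$ have stream function $\psi$. Then
\[
 \Big\la\one_{z<R}\,\frac{|\nabla\psi|^2}{a\varrho+\psi^2}\Big\ra\ \le\
 \frac{14}{\sqrt a}\,X[u].
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\sqrt{a\varrho}$, $y=\psi/\Lambda$ and $H=\Lambda^{-1}\arctan y$.
Then $|H|\le\frac\pi{2\Lambda}$ and
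\[
 \nabla H=\frac{\nabla\psi}{a\varrho+\psi^2}
 -\frac1{2\Lambda\varrho}\Big(\arctan y+\frac y{1+y^2}\Big)e_z .
\]
The bracket is increasing in $y$, so its modulus is at most $\frac\pi2$. Let
$\zeta(z)=\min\{1,(2-z/R)_+\}$, for which
$|\zeta'|\le3\varrho^{-1}\one_{z<2R}$. Since $\nabla\psi=0$ on
$\partial\Omega$, the mean of $\Div(\zeta H\nabla\psi)$ vanishes. This yields
\[
 \Big\la\zeta\frac{|\nabla\psi|^2}{a\varrho+\psi^2}\Big\ra
 \le\frac\pi{2\sqrt a}\Big\la\one_{z<2R}\Big(\varrho^{-1/2}|\Delta\psi|
 +\frac72\varrho^{-3/2}|v|\Big)\Big\ra .
\]
We have $|\Delta\psi|\le\sqrt2|\nabla u|$. From
$|v|\le\int_0^z|\partial_zv|\,dz'$ and Fubini's theorem we get
$\la\one_{z<2R}\varrho^{-3/2}|v|\ra\le2X[u]$. Since
$\frac\pi2(\sqrt2+7)<14$, the lemma follows.
\end{proof}

Fix a smooth function $f_0:[0,\infty)\to[0,1]$ with $f_0(0)=1$, $f_0=0$ on
$[1,\infty)$ and $|f_0'|\le2$. For $\rho\ge r$ let
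$f(\rho):=f_0(L^{-1}\ln(\rho/r))$. Then
\begin{equation}\label{f}
 f(r)=1,\qquad f=0\ \text{ on }[R,\infty),\qquad |f'(\rho)|\le\frac2{L\rho}.
\end{equation}

\begin{lemma}[Logarithmic cutoff]\label{lem-cut}
Let $u\in\cA_s$ have stream function $\psi$, and define
\[
 \eta:=f\Big(\varrho+\frac{\psi^2}a\Big),\qquad
 J_0:=e_x\int_0^\psi f'\Big(\varrho+\frac{y^2}a\Big)dy .
\]
Then $\eta=1$ for $z=0$, $\eta=0$ for $z\ge R$, $u\cdot\nabla\eta=\Div J_0$, and
\begin{equation}\label{three}
 \|\nabla\eta\|_2^2+\|J_0\|_2^2\ \lesssim\
 \frac1{L^2}\Big(\frac1r+aL+\frac{X[u]}{\sqrt a}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The values of $\eta$ follow from \eqref{f} and $\psi|_{z=0}=0$. Since
$u\cdot\nabla\psi=0$ and $u\cdot\nabla\varrho=\partial_x\psi$, we have
\[
 u\cdot\nabla\eta=f'(\varrho+\psi^2/a)\,\partial_x\psi=\Div J_0 .
\]
Both $\nabla\eta$ and $J_0$ vanish for $z\ge R$. For $z<R$, \eqref{f} gives
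\begin{align*}
 |J_0|&\le\frac2L\int_0^\infty\frac{dy}{\varrho+y^2/a}
 =\frac\pi L\sqrt{\frac a\varrho},\\
 |\nabla\eta|^2&\le\frac8{L^2}\,
 \frac{a^2+4\psi^2|\nabla\psi|^2}{(a\varrho+\psi^2)^2}
 \le\frac8{L^2\varrho^2}+\frac{32}{L^2}\,\frac{|\nabla\psi|^2}{a\varrho+\psi^2}.
\end{align*}
Now \eqref{three} follows from \eqref{CS}, from $\la\varrho^{-2}\ra\le1/r$ and
from Lemma \ref{lem-int}.
\end{proof}

For a time-dependent flow we apply this cutoff to a short time average of the
velocity. The outer scale $R$ is chosen so small that the errors due to the
time dependence are of lower order.

\begin{proposition}[Upper bound]\label{prp-upper}
Let $\Pe\ge1$, $\tau\ge0$ and $Q:=\min\{\tau,1\}\Pe^{4/3}$. Then every
$u\in\cA(\Pe,\tau)$ satisfies
\[
 \Nu[u]\ \lesssim\ \frac{\Pe^{2/3}}{\ln^{4/3}(2+Q)} .
\]
\end{proposition}

\begin{proof}
For $Q<64$ this is Lemma \ref{lem-bl} with $p=2$. For $Q\ge64$ we choose
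\[
 r:=\Pe^{-2/3},\qquad R:=Q^{1/6}r,\qquad a:=r^{-1}L^{-1/3},
\]
where $L=\frac16\ln Q$. Since $Q\le r^{-2}$, we have $2r\le R\le1$. We also note
that $r^2/\tau\le1/Q$.

\emph{Step 1: Averaging in time.} Let
$\tilde u(t):=r^{-2}\int_0^{r^2}u(t+s)\,ds$, with stream function $\tilde\psi$.
Then $\partial_t\tilde u=r^{-2}(u(\cdot+r^2)-u)$. By Jensen's inequality,
\eqref{ens} and \eqref{corr},
\begin{equation}\label{avg}
 \overline{\|\nabla\tilde u\|_2^2}\le\frac1{r^3},\qquad
 \overline{\|\nabla(u-\tilde u)\|_2^2}\le\frac1{Qr^3},\qquad
 \overline{\|\nabla\partial_t\tilde u\|_2^2}\le\frac1{Qr^7}.
\end{equation}
In the second estimate the upper limit is taken inside the integral over $s$.
Fatou's lemma allows this, because by \eqref{ens} the averages over long time
intervals are bounded uniformly in $s\in(0,r^2)$.

\emph{Step 2: The main term.} At each time let $\eta$ and $J_0$ be given by
Lemma \ref{lem-cut} for the field $\tilde u(t)$. Then
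$\partial_t\eta+u\cdot\nabla\eta=\Div(J_0+J_1+J_2)$, where
\[
 J_1:=(u-\tilde u)\eta,\qquad J_2:=-e_z\int_z^1\partial_t\eta\,dz' .
\]
By \eqref{CS} and \eqref{avg} we have
$\overline{X[\tilde u]}\lesssim L^{1/2}r^{-3/2}$. Hence \eqref{three} and the
choice of $a$ give
\[
 \overline{\|\nabla\eta\|_2^2+\|J_0\|_2^2}\ \lesssim\
 \frac{1+L^{2/3}}{rL^2}\ \lesssim\ \frac1{rL^{4/3}} .
\]

\emph{Step 3: The errors.} Both $J_1$ and $J_2$ vanish for $z\ge R$. We use
Poincar\'e's inequality on $(0,R)$ for functions which vanish at one endpoint.
It gives
\[
 \overline{\|J_1\|_2^2}\le R^2\,\overline{\|\nabla(u-\tilde u)\|_2^2}
 \le\frac{R^2}{Qr^3}=\frac1{rQ^{2/3}} .
\]
By \eqref{f},
\[
 |\partial_t\eta|\le\frac4L\,
 \frac{|\tilde\psi|\,|\partial_t\tilde\psi|}{a\varrho+\tilde\psi^2}\,\one_{z<R}
 \le\frac{2|\partial_t\tilde\psi|}{L\sqrt{ar}}\,\one_{z<R}.
\]
The function $\partial_t\tilde\psi$ and its $z$-derivative vanish at $z=0$.
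Three applications of Poincar\'e's inequality therefore yield
\[
 \overline{\|J_2\|_2^2}\le R^2\,\overline{\|\partial_t\eta\|_2^2}
 \le\frac{4R^6}{L^2ar}\,\overline{\|\nabla\partial_t\tilde u\|_2^2}
 \le\frac4{rL^{5/3}} .
\]
Both errors are $\lesssim r^{-1}L^{-4/3}$. Since $L\sim\ln(2+Q)$, the assertion
follows from Lemma \ref{lem-up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) We may assume $u\ne0$. We apply Lemmas \ref{lem-up} and \ref{lem-cut} with
$R=1$ and $a=(X[u]/L)^{2/3}$. This gives \eqref{BV}. The second claim is the
case $r=\frac12$.

(ii) Let $r=\Pe^{-2/3}$, $R=1$, $N=\lceil\log_2(1/r)\rceil\sim\ln\Pe$ and
$e_j=\|\one_{S_j}\nabla u\|_2$. If $\Pe$ is large in terms of $\alpha$, the
first term on the right of \eqref{BV} can be absorbed, and we obtain
$X[u]\gtrsim\alpha^{3/2}\Pe\sqrt N$. On the other hand, the Cauchy--Schwarz
inequality on $\{z<2^{-N}\}$ and on each $S_j$ gives
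$X[u]\le\Pe+\sum_{j\le N}e_j$. For large $\Pe$ and some $c=c(\alpha)>0$ we thus
have
\[
 \sum_{j\le N}e_j\ge2c\,\Pe\sqrt N,\qquad \sum_je_j^2\le\Pe^2 .
\]
Let $I=\{j\le N:e_j\ge c\,\Pe/\sqrt N\}$. Then
$c\,\Pe\sqrt N\le\sum_{j\in I}e_j\le|I|^{1/2}\Pe$, so that $|I|\ge c^2N$. At
most $c^2N/2$ indices satisfy $e_j^2>2\Pe^2/(c^2N)$. The remaining indices in
$I$ have the asserted property.

(iii) Testing the momentum equation with $u$ gives
$\|\nabla u\|_2^2=\Ra\,(\Nu-1)$. Hence $u\in\cA(\Pe,1)$ with
$\Pe:=(\Ra\,\Nu)^{1/2}\ge\Ra^{1/2}$. Proposition \ref{prp-upper} yields
$\Nu\lesssim(\Ra\,\Nu)^{1/3}(\ln\Ra)^{-4/3}$, and we solve for $\Nu$.
\end{proof}

\section{Proof of lower bound}\label{sec4}

All our flows consist of $n$ layers of rolls at each wall. Layer $j$ lies at a
distance of order $z_j:=4^{-j}$ from the wall. It has wave number $k_j$ and
speed $A_j$, and it reverses at a rate of order $\gamma_j$. The rate is chosen
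so that diffusion and reversal together balance the turnover:
$k_j^2+\gamma_j=A_j/z_j$.

\begin{lemma}[Layered rolls]\label{lem-rolls}
Let $k_1,\dots,k_n\in\frac{2\pi}\Gamma\mathbb N$ and $A_1,\dots,A_n>0$ satisfy
\begin{equation}\label{adm}
 \frac32\le\frac{k_{j+1}}{k_j}\le4,\qquad
 \frac14\le\frac{A_{j+1}}{A_j}\le4,\qquad
 k_jz_j\ge1,\qquad
 \gamma_j:=\frac{A_j}{z_j}-k_j^2\ge0 .
\end{equation}
Let $E_p:=\sum_jz_j(A_jk_j)^p$. Then there is a time-periodic $u\in\cA$, which
is steady if all $\gamma_j$ vanish, such that
\begin{enumerate}
\item $\Nu[u]\gtrsim\big(z_n+\sum_jA_j^{-1}\big)^{-1}$,
\item $\|\nabla u(t)\|_p^p\le C_pE_p$ for all $t$ and all $1\le p<\infty$,
\item $\overline{\|\nabla u(\cdot+s)-\nabla u\|_2^2}
 \le4s\,(\max_j\gamma_j)\,C_2E_2$ for all $s>0$.
\end{enumerate}
Here $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.} Let $d=\min\{z,1-z\}$. Fix a smooth function
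$\beta:[\frac14,1]\to[0,\frac\pi2]$ which equals $0$ near $\frac14$ and
$\frac\pi2$ near $1$. On $\{z_{j+1}\le d\le z_j\}$, $j\ge1$, we set
\[
 \chi_j=\sin\beta(d/z_j),\qquad \chi_{j+1}=\cos\beta(d/z_j).
\]
We set $\chi_1=1$ on $\{d\ge z_1\}$ and extend all $\chi_j$ by zero elsewhere.
Only $\chi_1,\dots,\chi_n$ will be used. These functions of $z$ are smooth, and
$|\chi_j^{(i)}|\lesssim z_j^{-i}$ for $i\le2$. The support of $\chi_j$ has
length $\lesssim z_j$ and meets only those of $\chi_{j\pm1}$. The function
$h:=\sum_{j\le n}\chi_j^2-1$ takes values in $[-1,0]$ and vanishes for
$d\ge z_n$. We define
\[
 u_j:=A_j\Big(-\frac{\chi_j'}{k_j}\sin k_jx,\ \chi_j\cos k_jx\Big)\in\cA_s,\qquad
 \xi_j:=\frac2{A_j}\chi_j\cos k_jx ,
\]
and we shall apply Lemma \ref{lem-low} with $\xi^\sigma:=\sum_j\sigma_j\xi_j$.

Since $k_jz_j\ge1$, we have $|\nabla u_j|\lesssim A_jk_j$. At most two layers
overlap at any point, so
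\[
 \Big\|\sum_jc_j\nabla u_j\Big\|_p^p\le C_p\sum_j|c_j|^pz_j(A_jk_j)^p
 \qquad\text{for all }c\in\R^n .
\]
Together with $|b_j|\le1$ and \eqref{bj}, this gives (ii) and (iii) for the
flow provided by Lemma \ref{lem-low}.

\emph{Step 2: Flux and Dirichlet form.} By orthogonality of the signs,
\begin{equation}\label{flux}
 \lla w^\sigma\xi\rra=\int_0^1\sum_j\chi_j^2\,dz\ge\frac12,\qquad
 \cD(\xi)\lesssim\sum_j\frac{z_j(k_j^2+\gamma_j)}{A_j^2}=\sum_j\frac1{A_j}.
\end{equation}

\emph{Step 3: The advection term.} A direct computation gives
\[
 u_i\cdot\nabla\xi_j=\frac{2A_i}{A_j}\Big(\frac{k_j}{k_i}\chi_i'\chi_j
 \sin k_ix\,\sin k_jx+\chi_i\chi_j'\cos k_ix\,\cos k_jx\Big).
\]
For $i=j$ this equals $(\chi_j^2)'$. Hence
\[
 u^\sigma\cdot\nabla\xi=h'+\sum_{j<n}\sigma_j\sigma_{j+1}g_j,\qquad
 g_j:=u_j\cdot\nabla\xi_{j+1}+u_{j+1}\cdot\nabla\xi_j ,
\]
and for $\Phi\in\cH$ we obtain
\begin{equation}\label{adv}
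 \lla\Phi\,u^\sigma\cdot\nabla\xi\rra
 =-\la h\,\partial_z\Phi_\emptyset\ra+\sum_{j<n}\la\Phi_{\{j,j+1\}}g_j\ra .
\end{equation}
The square of the first term is at most $2z_n\cD_\emptyset(\Phi)$.

By \eqref{adm} we have $|g_j|\lesssim z_j^{-1}$, and so
$\|g_j\|_2^2\lesssim z_j^{-1}$. The only horizontal wave numbers in $g_j$ are
$k_{j+1}\pm k_j\ge k_j/2$. With $I=\{j,j+1\}$, we can either estimate directly
or integrate by parts in $x$, which gives
\[
 |\la\Phi_Ig_j\ra|\le\|g_j\|_2
 \min\Big\{\|\Phi_I\|_2,\ \frac2{k_j}\|\partial_x\Phi_I\|_2\Big\}.
\]
It follows that
\[
 \la\Phi_Ig_j\ra^2\le\frac{4\|g_j\|_2^2}{k_j^2+\gamma_j}\,\cD_I(\Phi)
 \lesssim\frac{\cD_I(\Phi)}{A_j}.
\]
We insert this into \eqref{adv} and use the Cauchy--Schwarz inequality together
with \eqref{walsh} and \eqref{flux}. This shows that \eqref{hyp} holds with
$B^2\lesssim z_n+\sum_jA_j^{-1}$. Now (i) follows from Lemma \ref{lem-low} and
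the first estimate in \eqref{flux}.
\end{proof}

It remains to choose the parameters. We fix
$\kappa\in\frac{2\pi}\Gamma\mathbb N$ with $\kappa\ge1$.

\begin{proposition}[Lower bound]\label{prp-lower}
Let $\Pe\ge\Pe_0(\Gamma)$, $\tau\ge0$ and $Q=\min\{\tau,1\}\Pe^{4/3}$. Then
there is a time-periodic $u\in\cA(\Pe,\tau)$, which is steady if $\tau\ge1$,
such that
\[
 \sup_t\|\nabla u(t)\|_2\le\Pe,\qquad
 \Nu[u]\ \gtrsim\ \frac{\Pe^{2/3}}{\ln^{4/3}(2+Q)} .
\]
\end{proposition}

\begin{proof}
For integers $m,n\ge1$ and $1\le j\le n$ we set
\[
 l_j:=(n-m-j)_+,\qquad k_j:=\kappa\,2^{n+j-l_j},\qquad
 A_j:=\kappa^24^n2^{l_j/2}.
\]
Then $k_{j+1}/k_j\in\{2,4\}$, $A_{j+1}/A_j\in\{1,2^{-1/2}\}$,
$k_jz_j=\kappa2^{n-j-l_j}\ge1$ and $z_jk_j^2=\kappa^24^{n-l_j}\le A_j$. Thus
\eqref{adm} holds. There are at most $m+1$ layers with $l_j=0$. They are the
ones next to the wall, and they have $\gamma_j=0$. For the other layers
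$\gamma_j\le A_j/z_j\le\kappa^24^{2n-m}$. Since
$z_j(A_jk_j)^2=\kappa^64^{3n}2^{-l_j}$, there is $C_0=C_0(\Gamma)\ge1$ such
that
\[
 C_2E_2\le C_0\,m\,4^{3n},\qquad z_n+\sum_jA_j^{-1}\lesssim m\,4^{-n}.
\]

Let $m$ be the smallest integer with $4^m\ge4\kappa^2(2+Q)$, and let $n$ be the
largest integer with $C_0m4^{3n}\le\Pe^2$. Then
$m\sim\ln(2+Q)\lesssim\ln\Pe$. Hence $n\ge1$ for large $\Pe$, uniformly in
$\tau$, and $4^n\sim(\Pe^2/m)^{1/3}$. The flow of Lemma \ref{lem-rolls}
satisfies $\|\nabla u(t)\|_2\le\Pe$ and
\[
 \Nu[u]\gtrsim\frac{4^n}m\sim\frac{\Pe^{2/3}}{m^{4/3}} .
\]

To verify \eqref{corr} we note that $4^{2n}\le\Pe^{4/3}$. If $\tau\ge1$, then
$4^m\ge Q\ge4^{2n}$. In this case all $l_j$ vanish and $u$ is steady. If
$\tau<1$, then $4\tau\max_j\gamma_j\le4\kappa^2Q4^{-m}\le1$, and \eqref{corr}
follows from Lemma \ref{lem-rolls}(iii).
\end{proof}

\begin{proposition}[Noncritical constraints]\label{prp-p}
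The lower bounds in Theorem \ref{thm3} hold.
\end{proposition}

\begin{proof}
We use Lemma \ref{lem-rolls} with $n$ large and write $i=n-j$.

\emph{Time-dependent flows.} Let $k_j=\kappa4^j$ and
$A_j=\kappa^24^n2^{(1-1/p)i}$. Then \eqref{adm} holds, and
$z_j(A_jk_j)^p\sim4^{(2p-1)n}2^{-(p-1)i}$. Since $p>1$, summing the geometric
series gives
\begin{equation}\label{wall}
 \Nu[u]\gtrsim4^n,\qquad \sup_t\|\nabla u(t)\|_p^p\lesssim4^{(2p-1)n}.
\end{equation}

\emph{Steady flows.} Let $q_p:=4^{(1+p)/(3p)}$ and
$q:=\frac12(2+q_p)\in(\frac74,\frac52)$. We set
\[
 k_j:=\kappa\lceil4^nq^{-i}\rceil,\qquad A_j:=z_jk_j^2 .
\]
Since $4^nq^{-i}\ge(4/q)^n\to\infty$, the conditions \eqref{adm} hold for large
$n$, and all $\gamma_j$ vanish. Moreover,
\[
 A_j^{-1}\sim4^{-n}(q/2)^{2i},\qquad
 z_j(A_jk_j)^p\sim4^{(2p-1)n}(q_p/q)^{3pi}.
\]
If $p>2$, then $q_p<q<2$. Both sums are dominated by the term $i=0$, and we
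obtain \eqref{wall} again. If $p<2$, then $2<q<q_p$. Both sums are dominated by
the term $i=n-1$, and we obtain
\[
 \Nu[u]\gtrsim(4/q)^{2n},\qquad \|\nabla u\|_p\lesssim(4/q)^{3n}.
\]

In each case the bound on $\|\nabla u\|_p$ grows geometrically in $n$. The
assertion follows by taking the largest $n$ for which this bound is at most
$\Pe$.
\end{proof}

\end{document}
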